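\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cA{\mathcal{A}}
\def\fA{\mathfrak{A}}
\def\fB{\mathfrak{B}}
\def\fC{\mathfrak{C}}
\def\bn{\mathbf{n}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}

\title[Pair correlation for the disk]{The Berry--Tabor Pair Correlation Conjecture for the Disk and for Non-Quadratic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Laplace eigenvalues of the disk have Poisson pair correlation. The main step is a quantitative Oppenheim theorem for non-quadratic homogeneous functions on affine lattices, which needs no Diophantine condition and also applies to surfaces of revolution.
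\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma\subset\R^2\setminus\{0\}$ be a connected open cone, and let $F:\Sigma\to(0,\infty)$ be real analytic and homogeneous of degree two. Let $\cL\subset\R^2$ be an affine lattice, that is, a translate of a lattice. If $F$ is the Hamiltonian of an integrable billiard or geodesic flow written in action variables, the numbers $F(x)$, $x\in\cL$, are the leading terms of the quantum energy levels. Berry and Tabor \cite{BT} predicted that, symmetries aside, such levels typically have the local statistics of a Poisson process. For levels of density $c$, the pair correlation form of the conjecture says that the number of pairs below $E$ with difference in $[a,b]$ is asymptotic to $c^2(b-a)E$.

For quadratic $F$ this is a case of the quantitative Oppenheim problem in signature $(2,2)$. P.~Sarnak \cite{Sa} proved it for almost every form. The following is due to A.~Eskin, G.~A.~Margulis and S.~Mozes \cite{EMM2} when $\xi=0$, to J.~Marklof \cite{Ma} for the sum of two squares, and to G.~A.~Margulis and A.~Mohammadi in general.

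\begin{thm}[\cite{MM}]\label{t:MM}
Let $F(m,n)=m^2+A_1mn+A_2n^2$ be positive definite and let $\cL=\Z^2+\xi$. If one of the vectors $(A_1,A_2)$ and $\xi$ is Diophantine, then the values of $F$ on $\cL$ have Poisson pair correlation on intervals not containing $0$.
\end{thm}

There are now effective versions \cite{LMW}, a new proof for $\xi=0$ \cite{KO}, and results for three-dimensional boxes \cite{KMW} and for the Sutherland model \cite{Lu}. In all of them the levels are values of a quadratic polynomial. Non-quadratic $F$ have been treated in random models, starting with \cite{Si,Maj}. As far as we know, the conjecture was open for every specific billiard with curved boundary, the disk included. In this paper we treat individual non-quadratic $F$.

\begin{definition}
We call $F$ \emph{admissible} if
\begin{itemize}
\item[(i)] the curvature of the curve $\{F=1\}$ does not vanish (the twist condition), and
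\item[(ii)] this curve does not lie in an orbit of a one-parameter subgroup of $\GL_2(\R)$.
\end{itemize}
A pair $(x_1,x_2)\in\Sigma^2$ is \emph{exceptional} if $x_2=Bx_1$ for some $B\in\GL_2(\R)$ with $F\circ B=F$ near $x_1$.
\end{definition}

If $\Sigma=\R^2\setminus\{0\}$, condition (ii) just says that $F$ is not a quadratic form. Diagonal pairs are always exceptional.

Let $\Sigma_0\subset\Sigma$ be the cone over a compact arc, or over the whole circle. Let $F_0$ be continuous and homogeneous of degree zero on $\Sigma_0$. For $i=1,2$ let $\cL_i$ be an affine lattice, and let $\lambda_i:\cL_i\cap\Sigma_0\to\R$ satisfy
\begin{equation}\label{e:levels}
\lambda_i(x)=F(x)+F_0(x)+o(1)\qquad\text{as }\|x\|\to\infty.
\end{equation}
Put $c_i=\operatorname{area}\{x\in\Sigma_0:F(x)\le1\}/\covol(\cL_i)$. Let $\tilde N(a,b,E)$ be the number of non-exceptional pairs $(x_1,x_2)$ with $x_i\in\cL_i\cap\Sigma_0$, $\lambda_i(x_i)\le E$ and $a\le\lambda_1(x_1)-\lambda_2(x_2)\le b$.

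\begin{thm}\label{t:main}
Let $F$ be admissible. Then for all affine lattices $\cL_1,\cL_2$ and all $a<b$,
\[
\tilde N(a,b,E)\sim c_1c_2\,(b-a)\,E\qquad\text{as }E\to\infty.
\]
\end{thm}

For linear lattices this is a count of rational points of height $T=\sqrt E$ within $O(T^{-2})$ of the projective surface $F(x_1)=F(x_2)$. The asymptotic formula of J.-J.~Huang \cite{Hu} requires distance at least $T^{-2+\varepsilon}$. The closest earlier result at distance $T^{-2}$ is the sharp lower bound of A.~Smith \cite{Sm}, who applies Ratner's theorems to osculating quadrics. As in Theorem~\ref{t:MM}, the main difficulty lies in the upper bound.

\medskip
\textit{Eigenvalues of the disk.} Let $j_{\nu,n}$ and $j'_{\nu,n}$, $n\geq 1$, be the positive zeros of the Bessel function $J_\nu$ and of $J_\nu'$, with the usual convention $j'_{0,1}=0$. Take finitely many pairwise disjoint progressions $\nu_i+\varpi_i\Z$, $\varpi_i>0$. Let $\mathcal N$ be the set of their nonnegative elements, with finitely many possibly omitted. Put $c=\frac18\sum_i\varpi_i^{-1}$.

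\begin{thm}\label{t:disk}
Let $\lambda_1\le\lambda_2\le\cdots$ be either the numbers $j_{\nu,n}^2$ or the numbers $(j'_{\nu,n})^2$, where $\nu\in\mathcal N$ and $n\ge1$. Then for all $a<b$,
\[
\lim_{E\to\infty}\frac1E\,\#\{(l,m):\ l\ne m,\ \ \lambda_l,\lambda_m\le E,\ \ a\le\lambda_l-\lambda_m\le b\}=c^2(b-a).
\]
\end{thm}

The density of the sequence is $c$, so this is the Poisson value. For $\mathcal N=\{0,1,2,\dots\}$ the sequence is the Dirichlet or Neumann spectrum of the unit disk, with the angular modes $e^{\pm i\nu\phi}$ counted once. Thus \emph{the disk satisfies the Berry--Tabor conjecture for pair correlation}, and the limit is $(b-a)/64$. Other choices of $\mathcal N$ give circular sectors of every angle, and the disk with any central Aharonov--Bohm flux $\xi$, where $\mathcal N=\{|m-\xi|:m\in\Z\}$. The angle and the flux may be Liouville numbers.

Theorem~\ref{t:disk} is not a formal consequence of Theorem~\ref{t:main}, because $F$ and $F_0$ are singular in the direction of the whispering gallery modes. Our proofs give no rate of convergence and do not address higher correlations.

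\medskip
\textit{Surfaces of revolution.} Let $dr^2+f(r)^2d\phi^2$ be an analytic metric on the sphere which is \emph{simple}, meaning that the only critical point of $f$ is a nondegenerate maximum. Let $F$ be its Hamiltonian in action variables. It is analytic near the cone $\Sigma_0=\{(m,I):|m|\le I,\ I>0\}$; at the boundary rays this follows from the analytic Morse lemma. By a theorem of Colin de Verdi\`ere \cite{CdV}, the eigenvalues are indexed by $(\Z\times(\Z+\frac12))\cap\Sigma_0$ and satisfy \eqref{e:levels}. Since $F$ is even in $m$, the function $k$ of \eqref{e:curve} below is odd, so (ii) fails only for quadratic $F$. Theorem~\ref{t:main} therefore gives the following.

\begin{cor}
Let $M$ be an analytic simple surface of revolution which satisfies the twist condition on $\Sigma_0$, and suppose that $F$ is not a quadratic form. Then its Laplace eigenvalues satisfy $\tilde N(a,b,E)\sim(\operatorname{area}(M)/4\pi)^2(b-a)E$.
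\end{cor}

\textit{Outline of the proof.} As in \cite{MM}, the count is an average of an unbounded function on the space of affine lattices in $\R^4$. Rational planes of small covolume are the only obstacle to equidistribution. In \cite{MM} they are controlled by a Diophantine condition. We use a dichotomy in the direction which almost preserves such a plane. Either the quantity being followed grows in that direction, and a sublevel estimate saves a power, or it stays small, and we show that this is rare.

In our problem there is no orthogonal group. We use instead a moving frame along the surface $F(x_1)=F(x_2)$, as in \cite{Be}, and run the dichotomy along the asymptotic curves of this surface. Curvature takes the place of the Diophantine condition: a plane which stays small must be close to the graph of a symmetry of $F$. The resulting upper bound depends almost linearly on the height of the initial lattice in the cusp. After rescaling, this is enough to discard the whispering gallery modes.

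\section{A moving frame in the space of affine lattices}\label{s:frame}

Let $F$ be admissible. By (i), the curve $\{F=1\}$ has an analytic parametrization $\gamma:I\to\R^2$, periodic if the curve is closed, such that
\begin{equation}\label{e:curve}
\gamma''=\epsilon\gamma+k\gamma',\qquad \epsilon\in\{1,-1\}.
\end{equation}
This is the parametrization by centro-affine arclength. Condition (ii) says that the function $k$ is not constant. Put $D=|\det(\gamma,\gamma')|$. From \eqref{e:curve} and homogeneity,
\begin{equation}\label{e:taylor}
F(p\gamma+y\gamma')=p^2-\epsilon y^2+O(|y|^3/p)\qquad\text{for }|y|/p\text{ small}.
\end{equation}
In particular the Hessian of $F$ is invertible.

For $s=(s_1,s_2)\in I^2$ write $x_i=p_i\gamma(s_i)+y_i\gamma'(s_i)$, and define $g(s)\in\GL_4(\R)$ by
\[
g(s)(x_1,x_2)=(q,y_1,y_2,w),\qquad q=\tfrac12(p_1+p_2),\quad w=\epsilon(p_1-p_2).
\]
Then $|\det g(s)|^{-1}=D(s_1)D(s_2)$. The main term of $F(x_1)-F(x_2)$ is $\epsilon Q$, where $Q=2qw-y_1^2+y_2^2$. Differentiation gives
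\begin{equation}\label{e:ode}
\partial_ig=\big(E_i+eE_i^--k(s_i)P_i\big)g\qquad(i=1,2)
\end{equation}
with $e=\epsilon/2$. Here $P_i$ is the projection to the $y_i$-axis and, for $z=(q,y_1,y_2,w)$,
\begin{align*}
E_1z&=(0,-q,0,-y_1),& E_1^-z&=(-y_1,-w,0,0),\\
E_2z&=(0,0,-q,y_2),& E_2^-z&=(-y_2,0,w,0).
\end{align*}
These four matrices generate $\mathfrak{so}(Q)$. We have $[E_1,E_2]=0$ and $[E_i,E_i^-]=\operatorname{diag}(-1,0,0,1)$. Put
\[
a_T=\operatorname{diag}(T^{-1},1,1,T),\qquad u(r)=\exp(r_1E_1+r_2E_2).
\]
Conjugating \eqref{e:ode} by $a_T$ shows that for $T\ge1$ and bounded $r$,
\begin{equation}\label{e:unip}
a_Tg(s+r/T)=\big(u(r)+O(1/T)\big)\,a_Tg(s).
\end{equation}
The factor in parentheses and its inverse are bounded.

\medskip
\textit{General frames.} Our upper bounds use only \eqref{e:ode}. By a \emph{frame} we mean an invertible solution $g$ of \eqref{e:ode} near a closed square $S^+$, where $e\in\R$ and $k$ is analytic and nonconstant. We fix a closed square $S$ in the interior of $S^+$. Implied constants may depend on these data, but in Sections~\ref{s:moments} and~\ref{s:quasinull} they never depend on the lattice. They are also uniform over the compact analytic family
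\begin{equation}\label{e:family}
\begin{gathered}
e=\rho^2/2,\qquad k(s)=2\rho\cot(\rho s),\qquad 0\le\rho\le\tfrac14,\\
S=[1,2]^2,\qquad S^+=[\tfrac12,3]^2,\qquad g(1,1)=\mathrm{Id}.
\end{gathered}
\end{equation}

Put $\bn_\pm=(1,\pm1)$ and $k_\pm(s)=\frac12(k(s_1)\pm k(s_2))$. A \emph{symmetry line} is a line of direction $\bn_\pm$ along which $k_\mp$ vanishes identically. Since $k$ is analytic and nonconstant, only finitely many of them meet $S$. In \eqref{e:family} the only one is the diagonal.

For the frame of $F$, equation \eqref{e:curve} shows that $s_2=\pm s_1+c$ is a symmetry line if and only if $B\gamma(s_1)=\gamma(s_2)$ along it for some $B\in\GL_2(\R)$. It also shows that every local linear symmetry of $F$ arises in this way. So the directions of an exceptional pair form a point of a symmetry line.

\medskip
\textit{Heights.} Fix norms on the exterior powers of $\R^4$. Let $\Lambda\subset\R^4$ be a lattice, not necessarily unimodular. For a $\Lambda$-rational subspace $L$, let $v^L$ be the wedge product of a basis of $L\cap\Lambda$. Put
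\[
\alpha_0=1,\qquad\alpha_i(\Lambda)=\max_{\dim L=i}\|v^L\|^{-1},\qquad\alpha=\max_{0\le i\le4}\alpha_i.
\]
By Minkowski's second theorem, $\alpha(\Lambda)$ is comparable to the number of points of $\Lambda$ in the unit ball. Any translate of $\Lambda$ has $O(\alpha(\Lambda))$ points in a fixed ball. We write $\Lambda_T(s)=a_Tg(s)\Lambda$ and $v_T^L(s)=a_Tg(s)v^L$.

The next two theorems are proved in Section~\ref{s:proofs}. The first is false for $k\equiv0$, where the integral may grow like $\log T$.

\begin{thm}\label{t:upper}
For every frame, every $\eta>0$ and every lattice $\Lambda$,
\[
\sup_{T\ge1}\int_S\alpha(\Lambda_T(s))\,ds\ll_\eta\alpha(\Lambda)^{1+\eta}.
\]
The constant is independent of $\Lambda$ and is uniform in the family \eqref{e:family}.
\end{thm}

Now take the frame of $F$, and let $\cL=\cL_1\times\cL_2$. For $f\in C_c(I^2\times\{q>0\})$ put
\[
\hat f_T(s)=\sum_{z\in\cL}f(s,a_Tg(s)z).
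\]
Let $\tilde f_T(s)$ be the same sum with the exceptional pairs left out.

\begin{thm}\label{t:integral}
For every such $f$,
\[
\lim_{T\to\infty}\int\tilde f_T(s)\,ds=\frac1{\covol(\cL)}\iint f(s,z)D(s_1)D(s_2)\,dz\,ds.
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\phi\in C_c(\Sigma^2\times\R)$. We claim that
\begin{multline}\label{e:smooth}
\frac1{T^2}\sum\phi\Big(\frac{x_1}T,\frac{x_2}T,F(x_1)-F(x_2)\Big)\\
\longrightarrow\frac1{\covol(\cL)}\int\phi(q\gamma(s_1),q\gamma(s_2),t)\,\frac q2\,D(s_1)D(s_2)\,dq\,dt\,ds.
\end{multline}
The sum is over non-exceptional pairs in $\cL$, and each $s_i$ runs once over the curve. We may assume that the directions of both $x_i$ are confined to short arcs, and we restrict $s$ accordingly. Choose $0\le\chi\in C_c(\R^2)$ with integral one, and set
\[
f(s,z)=q^2\chi(y_1,y_2)\,\phi(q\gamma(s_1),q\gamma(s_2),\epsilon Q(z)).
\]
Fix $(x_1,x_2)$ and suppose that $z=a_Tg(s)(x_1,x_2)$ lies in a fixed compact subset of $\{q>0\}$. Then, by \eqref{e:taylor} and \eqref{e:ode},
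\[
\frac{x_i}T=q\gamma(s_i)+O(T^{-1}),\quad F(x_1)-F(x_2)=\epsilon Q(z)+O(T^{-1}),\quad\frac{\partial y_i}{\partial s_i}=-Tq+O(1).
\]
Changing variables from $s$ to $y$, we see that $T^2\int f(s,a_Tg(s)(x_1,x_2))\,ds$ differs from the summand in \eqref{e:smooth} by $o(1)$, uniformly. The difference vanishes unless the argument of $\phi$ lies in a fixed compact set. The same computation for a majorant of this set, together with Theorem~\ref{t:integral}, shows that $O(T^2)$ non-exceptional pairs are involved. So \eqref{e:smooth} follows from Theorem~\ref{t:integral} and the substitution $t=\epsilon Q$, $|dt|=2q\,|dw|$.

Take $T=\sqrt E$. Applying \eqref{e:smooth} on dyadic shells shows that pairs with $F(x_1)\le\zeta E$ contribute $O(\zeta E+1)$ to $\tilde N$. For the other pairs, the condition on $t=F(x_1)-F(x_2)$ is
\[
a\le t+F_0(x_1)-F_0(x_2)+o(1)\le b.
\]
Approximate the resulting region from inside and outside by continuous functions, and let $\zeta\to0$. The limit is $\frac14(b-a)(\int D)^2/\covol(\cL)$, where $D$ is integrated over the arc of $\Sigma_0$. This equals $c_1c_2(b-a)$.
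\end{proof}

\section{Moments below the critical exponent}\label{s:moments}

In this section and the next, $g$ is any frame, $\Lambda$ is any lattice, and $A=\alpha(\Lambda)\ge1$. A \emph{plane} is a two-dimensional $\Lambda$-rational subspace.

Write $[qy_1],[qy_2],\dots$ for the Pl\"ucker coordinates on $\bigwedge^2\R^4$, and put
\[
X_\pm=[qy_1]\pm[qy_2],\qquad Y_\pm=[qw]\pm[y_1y_2],\qquad Z_\pm=[y_1w]\mp[y_2w].
\]
We use the maximum norm in these coordinates. We write $v_\pm=(X_\pm,Y_\pm,Z_\pm)$ and $|X|=\max|X_\pm|$, and similarly for $Y$ and $Z$. Thus
\[
\|a_Tv\|=\max(|X|/T,\ |Y|,\ T|Z|).
\]
Decomposable vectors satisfy
\begin{equation}\label{e:plucker}
Y_+^2-2X_+Z_+=Y_-^2-2X_-Z_-.
\end{equation}
Let $\partial_\pm=\partial_1\pm\partial_2$. By \eqref{e:ode}, the coordinates of $g(s)v$ satisfy
\begin{equation}\label{e:system}
\begin{aligned}
\partial_+X_+&=-k_+X_+-k_-X_-,&\quad \partial_+X_-&=-2eY_--k_-X_+-k_+X_-,\\
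\partial_+Y_+&=-k_+(Y_+-Y_-),& \partial_+Y_-&=-2X_--2eZ_-+k_+(Y_+-Y_-),\\
\partial_+Z_+&=-k_+Z_+-k_-Z_-,& \partial_+Z_-&=-2Y_--k_-Z_+-k_+Z_-.
\end{aligned}
\end{equation}
The equations for $\partial_-$ are obtained by exchanging all subscripts $+$ and $-$. Setting $e=k=0$, we see that $u(r)$ preserves the splitting $v=(v_+,v_-)$. For $r=r_+\bn_++r_-\bn_-$ we get
\begin{equation}\label{e:poly}
Z_\pm(u(r)v)=Z_\pm-2Y_\pm r_\mp+2X_\pm r_\mp^2.
\end{equation}

The following adapts the system of inequalities of \cite[\S5]{EMM1} to frames.

\begin{prop}\label{p:moments}
For $0<\theta<1$ and $T\ge1$,
\[
\int_{S^+}\alpha(\Lambda_T(s))^\theta\,ds\ll_\theta A^\theta,\qquad
\int_{S^+}\alpha_i(\Lambda_T(s))^{2\theta}\,ds\ll_\theta A^{2\theta}\quad(i=1,3).
\]
\end{prop}

\begin{proof}
Let $0<\sigma<2$ if $i=1,3$, and $0<\sigma<1$ if $i=2$. We first show that, uniformly over unit vectors $v\in\bigwedge^i\R^4$,
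\begin{equation}\label{e:contract}
\int_{[0,1]^2}\|a_Nu(r)v\|^{-\sigma}dr\longrightarrow0\qquad\text{as }N\to\infty.
\end{equation}
The case $i=3$ reduces to $i=1$, since the two representations of $\mathrm{SO}(Q)$ are isomorphic. For $i=1$ let $P(r)$ be the $w$-coordinate of $u(r)v$. For $i=2$ let $P$ be the polynomial \eqref{e:poly} for the larger of $v_\pm$. In both cases $P$ has degree at most two and norm $\asymp1$, and $\|a_Nu(r)v\|\gg N|P|+|\nabla P|$.

If the leading coefficient ($q$ or $X_\pm$) is small, then $|P|+|\nabla P|\gg1$. Otherwise $|\nabla P|$ is comparable to the distance to a point if $i=1$, and to a line if $i=2$. So the functions $(|P|+|\nabla P|)^{-\sigma}$ are uniformly integrable. The set $\{|P|\le N^{-1/2}\}$ has measure $O(N^{-1/4})$, and \eqref{e:contract} follows.

Next recall from \cite[Lemma 5.6]{EMM1} that
\begin{equation}\label{e:submod}
\|v^{L\cap L'}\|\,\|v^{L+L'}\|\ll\|v^L\|\,\|v^{L'}\|.
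\end{equation}
Suppose $L$ realizes $\alpha_i(\Delta)$ for a lattice $\Delta$. Either it realizes $\alpha_i(a_Nu(r)\Delta)$ for all $r\in[0,1]^2$, or there is $L'\ne L$ of dimension $i$ with $\|v^{L'}\|\ll_N\|v^L\|$. Hence
\[
\int_{[0,1]^2}\alpha_i(a_Nu(r)\Delta)^\sigma dr\le o(1)\,\alpha_i(\Delta)^\sigma+C_N\max_{j\ge1}\big(\alpha_{i-j}(\Delta)\alpha_{i+j}(\Delta)\big)^{\sigma/2},
\]
where $o(1)\to0$ as $N\to\infty$.

Let $T$ be large in terms of $N$, and divide $S^+$ into squares of side between $1/(2T)$ and $1/T$. On a square with lower left corner $s_0$, \eqref{e:unip} gives
\[
\Lambda_{NT}(s_0+r/T)=\big(\mathrm{Id}+O(N^2/T)\big)a_Nu(r)\Lambda_T(s_0).
\]
Also $\alpha_i(\Lambda_T(s))\asymp\alpha_i(\Lambda_T(s_0))$ there, with constants independent of $N$. So for a suitable fixed $N$ and all large $T$,
\begin{equation}\label{e:margulis}
\int_{S^+}\alpha_i(\Lambda_{NT})^\sigma\le\frac14\int_{S^+}\alpha_i(\Lambda_T)^\sigma+C\int_{S^+}\max_{j\ge1}\big(\alpha_{i-j}\alpha_{i+j}\big)(\Lambda_T)^{\sigma/2}.
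\end{equation}
Take $\sigma=\theta$ and $\Phi=\sum_{i=1}^3\omega^{i(4-i)}\alpha_i^\theta$ with $\omega>0$ small. The exponent $i(4-i)$ is strictly concave, and $\alpha_0,\alpha_4\ll A$. So \eqref{e:margulis} gives $\int\Phi(\Lambda_{NT})\le\frac12\int\Phi(\Lambda_T)+O(A^\theta)$. For bounded $T$ we have $\alpha(\Lambda_T)\ll A$, and iteration proves the first bound. Now take $\sigma=2\theta$ and $i=1,3$. The last term of \eqref{e:margulis} is $O(A^{2\theta})$ by the first bound, and iteration proves the second.
\end{proof}

From now on $\frac34\le\theta<1$, and constants may depend on $\theta$. For $0<\delta\le1$, let $\fB_T(\delta)$ be the set of $s\in S^+$ at which two different planes have $\|v_T^L(s)\|\le\delta$. At such a point, \eqref{e:submod} gives $\alpha_1\alpha_3\gg\delta^{-2}$ or $\alpha_4\gg\delta^{-2}$. The latter forces $A\delta\gg1$. In either case Proposition~\ref{p:moments} yields
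\begin{equation}\label{e:two}
|\fB_T(\delta)|\ll A^2\delta^{2\theta}.
\end{equation}

Let $\fC_T(\delta,\zeta)$ be the set of $s\in S^+$ such that, for some plane $L$ and some sign, the vector $v=v_T^L(s)$ satisfies
\[
\|v\|\le\delta,\qquad\|v_\pm\|\ge\tfrac12\|v\|,\qquad|Z_\pm(v)|\le\zeta\delta.
\]

\begin{lem}\label{l:thin}
If $0<\delta\le1$ and $1/T\le\zeta\le1$, then $|\fC_T(\delta,\zeta)|\ll A^2(\zeta^{1/2}\delta^\theta+\delta^{2\theta})$.
\end{lem}

\begin{proof}
By Proposition~\ref{p:moments} we may assume that $\zeta$ is small, so that $T$ is large. Divide $S^+$ into squares of side $\asymp1/T$. By \eqref{e:unip} and \eqref{e:two}, the squares in which two different planes attain norm at most $\delta$ have total measure $O(A^2\delta^{2\theta})$.

In any other square which meets $\fC_T(\delta,\zeta)$ there is one relevant plane. Its norm is comparable throughout the square to a dyadic number $\delta'\ll\delta$. By \eqref{e:unip} and \eqref{e:poly}, the relevant coordinate $Z_\pm$ is a quadratic polynomial in $r$ of norm $\asymp\delta'$, up to an error $O(\delta'/T)=O(\zeta\delta)$. So our set occupies a fraction $O((\zeta\delta/\delta')^{1/2})$ of the square. The squares with a given $\delta'$ have total measure $O(A\delta'^\theta)$, by Proposition~\ref{p:moments}. Sum over $\delta'$, using $\theta>\frac12$.
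\end{proof}

\section{Quasinull planes}\label{s:quasinull}

Let $\ell$ be a symmetry line of direction $\bn_\pm$ which meets $S$. By \eqref{e:system} there is a unit vector $v_\ell\in\bigwedge^2\R^4$ such that $X_\pm$ is the only nonzero coordinate of $g(s)v_\ell$, for all $s\in\ell\cap S^+$. For the frame of $F$, it represents the graph of the symmetry $B$ attached to $\ell$.

Let $\cE_T$ be the set of planes $L$ such that, for one of these lines,
\[
\|v^L\|\le T^{1/4}\qquad\text{and}\qquad\dist(v^L,\R v_\ell)\le T^{-1/3}.
\]
Throughout this section $T\ge T_0A^{24}$, with $T_0$ a large constant. Then \emph{each $\ell$ contributes at most one plane to $\cE_T$}. Indeed, a reduced basis of $\Lambda$ shows that nonzero vectors of $\bigwedge^2\Lambda$ have length $\gg1/A$. Two independent ones therefore span area $\gg A^{-2}$, whereas two planes attached to $\ell$ would span area $O(T^{-1/12})$.

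The purpose of this section is to pass the critical exponent $1$ for all other planes.

\begin{prop}\label{p:saving}
There is $\eta_1>0$ such that for $0<\delta\le1$ the set
\[
\fA=\{s\in S:\ \|v_T^L(s)\|\le\delta\text{ for some plane }L\notin\cE_T\}
\]
has measure $O(A^2\delta^{1+\eta_1})$.
\end{prop}

Fix $\tau_1>0$ with $S+[-\tau_1,\tau_1]^2\subset S^+$. From now on $X,Y,Z$ denote the coordinates of $g(\cdot)v^L$. We restrict them to the segments $s+\tau\bn_\pm$, $|\tau|\le\tau_1$. Apply Lemma~\ref{l:good} with parameters $s$ and $v^L/\|v^L\|$, and also $\rho$ in the case \eqref{e:family}. It shows that these functions of $\tau$ satisfy \eqref{e:bernstein} and \eqref{e:good} with uniform constants $C$ and $\beta\le1$.

We first describe the planes which stay small along a whole segment. They are the counterpart of the quasinull subspaces of \cite{EMM2,MM}.

\begin{lem}\label{l:quasinull}
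Let $L$ be a plane, $h=\|v^L\|$, $s\in S$ and $0<\Delta\le1$. Suppose that $|Z|\le\Delta/T$ on one of the two segments through $s$. Then there is a symmetry line $\ell$ meeting $S$ with
\[
\dist(s,\ell)\ll(\Delta/Th)^{1/2},\qquad\dist(v^L,\R v_\ell)\ll(h\Delta/T)^{1/2}.
\]
\end{lem}

\begin{proof}
Say the direction is $\bn_+$, and put $\varrho=(h\Delta/T)^{1/2}$. Since $h\ge1/A$, we have $\Delta/T\le\varrho$, and $\varrho/h\le(A/T)^{1/2}$ is small.

We read the right column of \eqref{e:system} from bottom to top, using \eqref{e:bernstein} at each step. The last equation gives $Y_-\ll\Delta/T$ on the segment, and then \eqref{e:plucker} gives $Y_+\ll\varrho$. The middle equation gives $X_-\ll\varrho$. Hence $|X_+|\asymp h$ on the whole segment. The first equation now gives
\[
d(s):=\sup_{|\tau|\le\tau_1}|k(s_1+\tau)-k(s_2+\tau)|\ll\varrho/h.
\]

The continuous function $d$ vanishes on $S$ exactly along the symmetry lines of direction $\bn_+$. If $(s_1,s_2-\sigma)$ lies on such a line, then
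\[
k(s_2+\tau)-k(s_1+\tau)=\sigma k'(s_2+\tau)+O(\sigma^2).
\]
As $k'$ vanishes on no interval, $d(s)\gg|\sigma|$ for small $\sigma$. By compactness, $s$ is therefore within $O(\varrho/h)$ of a point $s^*$ of a symmetry line $\ell$ meeting $S$. This step is uniform in \eqref{e:family}, for both directions, because $k\gg1$ and $-k'\gg1$ there.

Finally $g(s^*)v^L=g(s)v^L+O(\varrho)$. So all coordinates of $g(s^*)v^L$ except $X_+$ are $O(\varrho)$, which is the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:saving}]
We will have $\eta_1\le1$, so the bound is trivial unless $A\delta$ is smaller than a small constant. Assume this. Let $s\in\fA$, let $L$ be a corresponding plane, and put $h=\|v^L\|\ge1/A$. At $s$ we have $|Y|,|Z|\le\delta$. Hence
\[
h\asymp|X(s)|\le\delta T,
\]
and in particular $\delta\ge T^{-2}$. Put $M=\delta^{-\beta/20}$. Then $M$ is large and $T\ge M^3$, so Lemma~\ref{l:thin} applies at time $T/M$ whenever $M^{-2}\le\zeta\le1$.

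By symmetry we may assume $|X_+(s)|\ge|X_-(s)|$. On the segment $s+\tau\bn_+$ consider
\[
\psi(\tau)=\max(|Y|,T|Z|).
\]
It satisfies \eqref{e:good}, and $\psi(0)\le\delta$. There are three cases.

\smallskip
\textit{Case 1: $|X(s)|\le\delta TM^{-1/4}$.} The vector $v^L_{T/M}(s)$ has norm at most $\delta M^{3/4}$, and its $Z$-coordinates are at most $\delta/M$. So $s\in\fC_{T/M}(\delta M^{3/4},M^{-7/4})$. By Lemma~\ref{l:thin}, these points have measure
\[
\ll A^2\big(\delta^\theta M^{-1/8}+(\delta M)^{2\theta}\big).
\]

\smallskip
\textit{Case 2: $|X(s)|>\delta TM^{-1/4}$, and $\psi$ reaches $\delta M^{1/2}$ for some $|\tau|\le M^{-1/2}$.} Let $J$ be the largest open segment of direction $\bn_+$, centred at $s$, on which $\psi<\delta M^{1/2}$. Its length is $O(M^{-1/2})$.

Along $J$ the coordinates $X_\pm$ change by $O(M^{-1/2}h)$. So on $J$,
\[
\tfrac12\delta TM^{-1/4}\le|X|\le2\delta T,\qquad|X_+|\ge\tfrac12|X|.
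\]
By \eqref{e:system} we have $\partial_+Z_+=O(|Z|)$, so $T|Z_+|\ll\delta$ on all of $J$. At time $T/M$ the $X$-coordinates are therefore the largest, and
\[
J\subset\fC:=\fC_{T/M}(2\delta M,CM^{-2}),\qquad|\fC|\ll A^2\big(\delta^\theta+(\delta M)^{2\theta}\big).
\]

On the other hand $\|v_T^L\|\le\delta M^{1/2}$ on $J$. Put $\fB=\fB_T(\delta M^{1/2})$. At a point of $(J\cap\fA)\setminus\fB$, the plane of norm at most $\delta$ can only be $L$, so $\psi\le\delta$ there. Since $\sup_J\psi=\delta M^{1/2}$, \eqref{e:good} gives
\[
|(J\cap\fA)\setminus\fB|\ll M^{-\beta/2}|J|.
\]
On each line of direction $\bn_+$, any compact set of points of Case 2 is covered by finitely many of the segments $J$, with multiplicity at most two. Sum over these segments and integrate over the lines. The points of Case 2 thus have measure
\[
\ll|\fB|+M^{-\beta/2}|\fC|\ll A^2\big(\delta^\theta M^{-\beta/2}+(\delta M)^{2\theta}\big).
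\]

\smallskip
\textit{Case 3: $\psi<\delta M^{1/2}$ for all $|\tau|\le M^{-1/2}$.} Apply \eqref{e:good} on $[-\tau_1,\tau_1]$. It gives $\psi\ll\delta M^{1/\beta}=\delta^{19/20}$ on this whole interval. So Lemma~\ref{l:quasinull} applies with $\Delta=\delta^{9/10}$.

If $h\le T^{1/4}$, then $\dist(v^L,\R v_\ell)\ll T^{-3/8}$ and $L\in\cE_T$, which is excluded. So $h>T^{1/4}$. Using $1/T\ll\delta/h$ twice, we get
\[
\dist(s,\ell)\ll(\Delta\delta)^{1/2}/h\ll\delta^{19/20}T^{-1/4}\ll\delta^{6/5}.
\]
These points have measure $O(\delta^{6/5})$.

\smallskip
The exponent in $M=\delta^{-\beta/20}$ does not depend on $\theta$. Taking $\theta$ close to $1$ makes all three bounds $O(A^2\delta^{1+\eta_1})$.
\end{proof}

The planes of $\cE_T$ are estimated one at a time.

\begin{lem}\label{l:single}
For $0\ne v\in\bigwedge^2\R^4$ we have $\int_S\|a_Tg(s)v\|^{-1}ds\ll\|v\|^{-1}$.
\end{lem}

\begin{proof}
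Let $\|v\|=1$, and let $\delta$ be smaller than a small constant. If $\|a_Tg(s)v\|\le\delta$, then $\delta\gg1/T$ and $|Y|,|Z|\le\delta$ at $s$. So one of $X_\pm$, say $X_+$, has size $\asymp1$. By \eqref{e:system},
\begin{equation}\label{e:second}
\partial_-^2Z_+=4X_++O(|Y|+|Z|).
\end{equation}
Hence $|\partial_-^2Z_+|\gg1$ on a ball of fixed radius about $s$. In that ball the set $\{|Z_+|\le\delta/T\}$ has measure $O((\delta/T)^{1/2})$. The same bound follows for the set $\{s\in S:\|a_Tg(s)v\|\le\delta\}$. It remains to sum $\delta^{-1}(\delta/T)^{1/2}$ over dyadic $\delta\gg1/T$.
\end{proof}

\section{Proofs of Theorems~\ref{t:upper} and~\ref{t:integral}}\label{s:proofs}

For $T\ge T_0A^{24}$, define $\alpha^\flat_T(s)$ in the same way as $\alpha(\Lambda_T(s))$, but omitting the planes of $\cE_T$. We may assume $\eta_1\le\frac12$. Propositions~\ref{p:moments} and~\ref{p:saving} give
\begin{equation}\label{e:tail}
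|\{s\in S:\alpha_T^\flat(s)\ge R\}|\ll A^2R^{-1-\eta_1}\qquad(R\ge1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
If $T<T_0A^{24}$, then $\alpha(\Lambda_T)\ll TA\ll A^{25}$. By Proposition~\ref{p:moments} the integral is $O(A^{25(1-\theta)+\theta})$.

Otherwise, the planes of $\cE_T$ contribute $O(A)$ by Lemma~\ref{l:single}. The integral of $\alpha_T^\flat$ over the set where $\alpha_T^\flat\ge A^{2/\eta_1}$ is $O(1)$ by \eqref{e:tail}. Over the rest of $S$ it is $O(A^{2(1-\theta)/\eta_1+\theta})$ by Proposition~\ref{p:moments}. Now take $\theta$ close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:integral}]
Let $\Lambda$ be the lattice underlying $\cL$. Constants may now depend on $\cL$ and $f$. By a partition of unity, we may assume that $s$ is confined to a small square $S$ and that every symmetry line meeting $S$ passes through its centre. We first prove
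\begin{equation}\label{e:UI}
\lim_{R\to\infty}\limsup_{T\to\infty}\int_{|\tilde f_T|>R}|\tilde f_T|\,ds=0.
\end{equation}
We have $|\tilde f_T|\ll\alpha_T^\flat+\sum_{L\in\cE_T}\|v_T^L\|^{-1}$. The functions $\alpha_T^\flat$ are uniformly integrable by \eqref{e:tail}. It remains to treat each symmetry line $\ell$. Let $B$ be the corresponding symmetry.

Suppose the graph of $B$ is not $\Lambda$-rational. By discreteness, the plane of $\cE_T$ attached to $\ell$, if there is one, has $\|v^L\|\to\infty$ as $T\to\infty$. By Lemma~\ref{l:single} its term has integral $o(1)$.

Suppose the graph of $B$ is a rational plane $L$. For large $T$ it is the plane of $\cE_T$ attached to $\ell$. Say $\ell$ has direction $\bn_+$. On $\ell$ we have $Z_+=\partial_-Z_+=0$. So \eqref{e:second} gives $\|v_T^L(s)\|\gg T\dist(s,\ell)^2$ on $S$, as $S$ is small. Fix $\zeta>0$, and let $W$ be the strip $\dist(s,\ell)\le(\zeta/T)^{1/2}$. Outside $W$ the term of $L$ is $O(1/\zeta)$.

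Inside $W$ we count points on the translates of $L$. Let $(x_1,x_2)$ contribute to $\tilde f_T(s)$ for some $s\in W$, and put $d=x_2-Bx_1$. Then $|d|\ll1+(\zeta T)^{1/2}$, and $d\ne0$ because the pair is not exceptional. Since $L$ is rational, $d$ lies in a fixed affine lattice. So $|d|\gg1$, and there are $O(1+\zeta T)$ possible $d$.

For each $d$, the point $x_2$ satisfies $F(x_2)-F(x_2-d)=O(1)$. It lies in a convex region of diameter $O(T)$ on which the Hessian of $F$ is nearly constant and invertible. Hence, along one of two fixed basis vectors of the lattice underlying $\cL_2$, the derivative of $F(x)-F(x-d)$ has constant sign and size $\gg1$. This leaves $O(T)$ choices of $x_2$. Each pair contributes for a set of $s$ of measure $O(T^{-2})$, since $y_1$ and $y_2$ must be bounded. Therefore
\[
\int_W|\tilde f_T|\,ds\ll\zeta+1/T.
\]
As $\zeta$ is arbitrary, \eqref{e:UI} follows.

An exceptional pair contributes to $\hat f_T(s)$ only if $s$ is within $O(1/T)$ of a symmetry line. So $\tilde f_T=\hat f_T$ outside a set of measure $O(1/T)$.

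Put $V(s)=\covol(\cL)/(D(s_1)D(s_2))$. Then $\Delta_T(s)=V(s)^{-1/4}a_Tg(s)\cL$ is a unimodular affine lattice, and $\hat f_T(s)$ is a fixed continuous function of $(s,\Delta_T(s))$. By Theorem~\ref{t:equi} the distributions of this pair are tight. Write a subsequential limit as $ds\,d\mu_s$. By \eqref{e:unip}, almost every $\mu_s$ is invariant under $U=\exp(\R E_1)$. By Theorem~\ref{t:equi}, applied to subsquares of $S$, almost every $\mu_s$ projects to Haar measure on the space of lattices. Now \eqref{e:UI} and Lemma~\ref{l:siegel} show that, along the subsequence,
\[
\int\tilde f_T\,ds\longrightarrow\iint f(s,V(s)^{1/4}z)\,dz\,ds=\iint\frac{f(s,z)}{V(s)}\,dz\,ds.
\]
The limit does not depend on the subsequence, and the theorem is proved.
\end{proof}

\section{Proof of Theorem~\ref{t:disk}}\label{s:disk}

Define $F$ by $F(R\gamma(t))=R^2$, where
\[
\gamma(t)=\Big(\cos t,\ \frac{\sin t-t\cos t}\pi\Big),\qquad0<t<\pi.
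\]
One checks that
\[
\gamma''=\gamma+2\cot t\cdot\gamma',\qquad D(t)=\frac{\sin^2t}\pi.
\]
So $F$ is admissible, with $k(t)=2\cot t$. The symmetry lines are $t_1=t_2$ and $t_1+t_2=\pi$. In the quadrant $0<t\le\pi/2$ the only exceptional pairs are therefore the diagonal ones. The part of $\{F\le1\}$ in this quadrant has area $\frac12\int_0^{\pi/2}D=\frac18$.

To $j=j_{\nu,n}$ we attach $\kappa=n-\frac14$, and to $j=j'_{\nu,n}$ we attach $\kappa=n-\frac34$. The points $x=(\nu,\kappa)$ lie in finitely many disjoint affine lattices. Write $x=R\gamma(t)$ and $\lambda(x)=j^2$. Note that $Rt^3\asymp\kappa\gg1$.

\begin{lem}\label{l:bessel}
For all $\nu\ge0$ and $n\ge1$ we have $|j-R|\ll(Rt^4)^{-1}\ll R^{1/3}$, and hence $\lambda(x)=F(x)+O(t^{-4})$. On each sector $t_0\le t\le\pi/2$, the expansion \eqref{e:levels} holds with
\[
F_0=\frac{3+2\cos^2t}{12\sin^4t}\quad\text{for }j_{\nu,n},\qquad F_0=-\frac{9-2\cos^2t}{12\sin^4t}\quad\text{for }j'_{\nu,n}.
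\]
\end{lem}

\begin{proof}
For $r\ge\nu$ let $G(r)=\sqrt{r^2-\nu^2}-\nu\arccos(\nu/r)$. Then $G(R)=\pi\kappa$, $G'(R)=\sin t$ and $G(r)\asymp(r^2-\nu^2)^{3/2}/r^2$. Let $\vartheta_\nu$ and $\varphi_\nu$ be the standard phases of the Hankel function $H=J_\nu+iY_\nu$ and of $H'$. They equal $\pi(n-\frac12)$ at $j_{\nu,n}$ and at $j'_{\nu,n}$ respectively. Their Debye approximations are
\[
\vartheta^*=G-\frac\pi4-\frac{3r^2+2\nu^2}{24(r^2-\nu^2)^{3/2}},\qquad
\varphi^*=G+\frac\pi4+\frac{9r^2-2\nu^2}{24(r^2-\nu^2)^{3/2}}.
\]
By the enclosures of Filonov, Levitin, Polterovich and Sher \cite[\S1]{FLPS}, for $r>\nu\ge0$,
\[
\vartheta^*<\vartheta_\nu<G-\tfrac\pi4,\qquad G+\tfrac\pi4<\varphi_\nu<\max\Big(\varphi^*,\ \tfrac\pi4+\sqrt{\tfrac32}\Big).
\]
These imply $G(j)=\pi\kappa+O(1/\kappa)$. For $j'_{\nu,n}$ with $n\ge2$ one also uses $j'_{\nu,n}>j_{\nu,n-1}$, to know that $G(j)\gg\kappa$. For $j'_{\nu,1}$ one has $0\le G(j)\le\pi\kappa$.

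For large $\kappa$ we conclude that $|j-R|\ll1/(\kappa t)$. For bounded $\kappa$, both $j-\nu$ and $R-\nu$ are $O(1+\nu^{1/3})=O(1/t)$. This proves the first assertion.

The second follows from the estimates $\vartheta_\nu-\vartheta^*,\ \varphi_\nu-\varphi^*=O(r^{-3})$, valid uniformly for $\nu/r\le c_0<1$. To verify them, note that $r^{1/2}H$ and $r^{3/2}(r^2-\nu^2)^{-1/2}H'$ solve $y''+\mathcal Vy=0$ with, respectively,
\[
\mathcal V=1-\frac{\nu^2-1/4}{r^2},\qquad \mathcal V=1-\frac{\nu^2-1/4}{r^2}-\frac{r^2+2\nu^2}{(r^2-\nu^2)^2}.
\]
For $\phi=\vartheta^*$ or $\varphi^*$, the function $(\phi')^{-1/2}e^{i\phi}$ solves the same kind of equation with potential $\phi'^2+\phi'''/(2\phi')-\frac34(\phi''/\phi')^2$. By direct computation this is $\mathcal V+O(r^{-4})$ in the stated range. Variation of constants from $r=\infty$ gives the claim.
\end{proof}

For a finite set $\cA$ of our points $x$, put
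\[
\|\cA\|^2=\sum_{m\in\Z}\#\{x\in\cA:m\le\lambda(x)<m+1\}^2.
\]
The quantity $\|\cA\|$ is subadditive in $\cA$. By Cauchy--Schwarz, the number of pairs in $\cA\times\cA'$ with $a\le\lambda(x)-\lambda(x')\le b$ is $O(\|\cA\|\,\|\cA'\|)$. The next estimate controls the whispering gallery modes.

\begin{prop}\label{p:gallery}
For $t_0\le\frac14$ and $E\ge1$ we have $\|\{x:\lambda(x)\le E,\ t<t_0\}\|^2\ll t_0E$.
\end{prop}

\begin{proof}
It suffices to treat one affine lattice, a translate of $\varpi\Z\times\Z$. Put $\Lambda=(\varpi\Z\times\Z)^2$. Let $\cA$ be a nonempty block $R_0\le R\le2R_0$, $\rho\le t\le2\rho$, where $\rho\le t_0$. We show that
\begin{equation}\label{e:block}
\|\cA\|^2\ll R_0^2\rho.
\end{equation}
The proposition follows by summing square roots over dyadic $R_0\ll\sqrt E$ and $\rho\le t_0$.

Let $g$ be the frame of $F$, and put
\[
g_\rho(s)=\rho^2a_{1/\rho}\,g(\rho s),\qquad T=\max(1,R_0\rho^3)\asymp R_0\rho^3.
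\]
By \eqref{e:ode}, $g_\rho(s)g_\rho(1,1)^{-1}$ is the frame \eqref{e:family}.

Let $z=(x_1,x_2)\in\cA^2$ satisfy $|\lambda(x_1)-\lambda(x_2)|\le1$, and write $x_i=R_i\gamma(t_i)$. By Lemma~\ref{l:bessel}, $|R_1-R_2|\ll(R_0\rho^4)^{-1}$. At the point $s^0=(t_1,t_2)/\rho\in[1,2]^2$ we therefore have
\[
g_\rho(s^0)z=\big(O(T),0,0,O(1/T)\big).
\]
By \eqref{e:unip}, $a_Tg_\rho(s)z$ is bounded for $|s-s^0|\le1/T$. Integrating in $s$ and applying Theorem~\ref{t:upper}, we obtain
\[
\|\cA\|^2\ll T^2\int_{[1,2]^2}\alpha(a_Tg_\rho(s)\Lambda)\,ds\ll R_0^2\rho^6\,\alpha(g_\rho(1,1)\Lambda)^{5/4}.
\]

To estimate the last height, we count $(\nu_1,\kappa_1,\nu_2,\kappa_2)\in\Lambda$ whose image under $g_\rho(1,1)$ lies in the unit ball. Writing $(\nu_i,\kappa_i)=p_i\gamma(\rho)+y_i\gamma'(\rho)$, we have
\[
p_i\ll\rho^{-3},\qquad y_i\ll\rho^{-2},\qquad p_1-p_2\ll\rho^{-1}.
\]
Now $\gamma(\rho)=(O(1),O(\rho^3))$ and $\gamma'(\rho)=(O(\rho),O(\rho^2))$. Hence $\nu_1\ll\rho^{-3}$, $\nu_1-\nu_2\ll\rho^{-1}$ and $\kappa_1,\kappa_2\ll1$. So $\alpha(g_\rho(1,1)\Lambda)\ll\rho^{-4}$, and \eqref{e:block} follows.
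\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:disk}]
First suppose that no orders are omitted from $\mathcal N$. Fix a small $t_0>0$. Split the points with $\lambda(x)\le E$ into $\cA$, where $t\ge t_0$, and $\cA'$, where $t<t_0$.

By Lemma~\ref{l:bessel}, Theorem~\ref{t:main} applies on the sector $t_0\le t\le\pi/2$ to each pair of our affine lattices. So the number of pairs of distinct points of $\cA$ with difference in $[a,b]$ is asymptotic to $c(t_0)^2(b-a)E$. Here $c(t_0)\to c$ as $t_0\to0$.

The same statement for $[-1,1]$, with the diagonal added, gives $\|\cA\|^2\ll E$ for large $E$, with a constant independent of $t_0$. By Proposition~\ref{p:gallery}, the number of pairs involving $\cA'$ is then $O(t_0^{1/2}E)$. Let $E\to\infty$ and then $t_0\to0$.

Finally, the points of a single order $\nu$ form a set with $\|\cdot\|^2\ll\sqrt E$. Omitting finitely many orders therefore changes the count by $O(E^{3/4})$.
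\end{proof}

\appendix
\section{Equidistribution of the expanding frames}

Let $G=\SL_4(\R)$, $\Gamma=\SL_4(\Z)$ and $U=\exp(\R E_1)$. Given a frame $g$ and a lattice $\Lambda$, fix a suitably oriented basis of $\Lambda$. Rescaling gives $g^1(s)\in G$ such that $g^1(s)\Z^4$ is homothetic to $g(s)\Lambda$. It satisfies \eqref{e:ode} with $P_i$ replaced by $P_i^0=P_i-\frac14\mathrm{Id}$.

\begin{thm}\label{t:equi}
As $T\to\infty$, the points $a_Tg^1(s)\Gamma$, $s\in S$, equidistribute in $G/\Gamma$.
\end{thm}

We use the method of N.~Shah \cite{Sh} for expanding curves; see also \cite{EM,Ya}. For a finite-dimensional representation $V$ of $G$, let $V^j$ be the subspace on which $a_T$ acts by $T^j$.

\begin{lem}\label{l:linear}
Let $v\in V$.
\begin{itemize}
\item[(i)] If $g^1(s)v\in V^{<0}$ along a segment $s_2=\mathrm{const}$, then $v=0$.
\item[(ii)] If $g^1(s)v\in V^{\le0}$ for all $s\in S$, then $v$ is fixed by $G$.
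\end{itemize}
\end{lem}

\begin{proof}
Let $v_j(s)$ be the component of $g^1(s)v$ in $V^j$.

(i) Suppose $v\neq0$, and let $j$ be maximal with $v_j\not\equiv0$ on the segment. The weight $j+1$ part of \eqref{e:ode} gives $E_1v_j=0$. Since $E_1$ and $E_1^-$ generate a copy of $\mathfrak{sl}_2$, this forces $j\ge0$.

(ii) We may assume that $V$ has no nonzero $G$-fixed vector, and we suppose $v\ne0$. The weight one part of \eqref{e:ode} gives $E_1v_0=E_2v_0=0$. As $v_0$ has weight zero, it is also killed by $E_1^-$ and $E_2^-$, and hence by $\mathfrak h=\mathfrak{so}(Q)$. This holds for all $s$, so $\partial_1v_0$ is killed by $\mathfrak h$ too. The weight zero part reads
\[
\partial_1v_0=E_1v_{-1}-k(s_1)P_1^0v_0.
\]
By (i) we can choose $s$ with $v_0\ne0$ and $k(s_1)\ne0$.

Write $\mathfrak{sl}_4=\mathfrak h\oplus\mathfrak m$, where $\mathfrak m$ is the irreducible $\mathfrak h$-module of traceless $Q$-symmetric matrices. Note that $P_1^0\in\mathfrak m$. The map $\mathfrak m\to V$, $\xi\mapsto\xi v_0$, is $\mathfrak h$-equivariant and nonzero. So it has an equivariant left inverse $\pi$, which kills all $\mathfrak h$-fixed vectors. Applying $\pi$ gives
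\[
k(s_1)P_1^0=[E_1,\pi(v_{-1})].
\]
Multiply by $P_2$ and take traces. The right side gives $0$, because $P_2$ commutes with $E_1$. The left side gives $-k(s_1)/4$. This is a contradiction.
\end{proof}

We recall what we need from Ratner's classification \cite{Ra} and from the linearization technique of Dani and Margulis \cite{DM}; see \cite[\S\S2--3]{MS}. Let $\mu$ be a $U$-invariant probability measure on $G/\Gamma$ other than Haar measure. Then there exist a representation $V$, a vector $p\in V$ not fixed by $G$, a subspace $V'\subset V$, and a compact set $K\subset G$ with the following properties.
\begin{itemize}
\item[(a)] The orbit $\Gamma p$ is closed and discrete, $Kp\subset V'$, and $\mu(K\Gamma/\Gamma)>0$.
\item[(b)] For every compact symmetric set $\mathcal D\subset V'$ there are neighbourhoods $\Phi$ of $\mathcal D$ and $\Psi$ of $K\Gamma/\Gamma$ such that, for $h\Gamma\in\Psi$, the set $h\Gamma p\cap\Phi$ has at most one element up to sign.
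\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:equi}]
By Proposition~\ref{p:moments} and \eqref{e:unip}, any limit $\mu$ along a sequence $T_n\to\infty$ is a $U$-invariant probability measure. Suppose it is not Haar measure. Take $V,p,V',K$ as above, with $\mu(K\Gamma/\Gamma)>2\varepsilon>0$.

Use the maximum norm for a basis of $V$ adapted to $V'$. Choose $R>\max\|Kp\|$ and a small $\zeta>0$. Apply (b) to $\mathcal D=\{v\in V':\|v\|\le R/\zeta\}$. For small $b>0$, the unit ball of the norm
\[
\|v\|_*=\max\big(\zeta\|v\|/R,\ \dist(v,V')/b\big)
\]
lies in $\Phi$. Let $\Psi_0$ be the set of $h\Gamma\in\Psi$ such that $h\Gamma p$ contains a vector with $\|\cdot\|_*<\zeta$. It is a neighbourhood of $K\Gamma/\Gamma$.

Write $S=J_1\times J_2$, and fix $T$ and $s_2$. The functions $\psi_v(s_1)=\|a_Tg^1(s)v\|_*$, $v\in\Gamma p$, satisfy \eqref{e:good} with constants independent of $T,s_2,v,\zeta$ and $b$. Suppose that no $\psi_v$ is less than $1$ on all of $J_1$. Then $\psi_v$ has supremum $1$ on each component of $\{\psi_v<1\}$. By (b), a point of such a component can be mapped into $\Psi_0$ only if $\psi_v<\zeta$ there. These components cover all the visits to $\Psi_0$. Passing to a subcover of multiplicity at most two, we find that the proportion of $J_1$ mapped into $\Psi_0$ is $O(\zeta^\beta)$. We fix $\zeta$ so that this is less than $\varepsilon$.

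For large $n$, the proportion of $S$ mapped into $\Psi_0$ exceeds $2\varepsilon$. So for a proportion at least $\varepsilon$ of $s_2\in J_2$ there is $v_n\in\Gamma p$ with $\sup_{s_1}\|a_{T_n}g^1(s)v_n\|_*\le1$. For a set of $s_2$ of positive measure, this occurs for infinitely many $n$.

Fix such an $s_2$. By Lemma~\ref{l:linear}(i), the supremum over $s_1$ of the norm of the $V^{\ge0}$-component of $g^1(s)v$ is a norm in $v$. So the $v_n$ are bounded, and by (a) they equal one vector $v$ along a subsequence. Then $g^1(s)v\in V^{\le0}$ for all $s_1$.

As $\Gamma p$ is countable, one $v$ serves for a set of $s_2$ of positive measure. By analyticity $g^1(s)v\in V^{\le0}$ on all of $S$. This contradicts Lemma~\ref{l:linear}(ii).
\end{proof}

The next lemma extends the Siegel formula of \cite[\S2]{MM}. It lets us treat all shifts of the lattice at once.

\begin{lem}\label{l:siegel}
Let $\mu$ be a $U$-invariant probability measure on the space of unimodular affine lattices in $\R^4$ which projects to Haar measure on $G/\Gamma$. Then for $f\in C_c(\{q\ne0\})$,
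\[
\int\sum_{z\in\Delta}f(z)\,d\mu(\Delta)=\int_{\R^4}f(z)\,dz.
\]
\end{lem}

\begin{proof}
The left side defines a Radon measure $\iota$ on $\R^4$, because $\alpha$ is integrable on $G/\Gamma$. Haar measure is $U$-ergodic, so we may assume that $\mu$ is ergodic. By \cite{Ra}, $\mu$ is the invariant measure on a closed orbit of a connected subgroup $H\supset U$ of $G\ltimes\R^4$. This subgroup projects onto $G$, so $H\cap\R^4$ is either $\R^4$ or trivial.

In the first case $\iota$ is translation invariant. In the second case $H$ is the stabilizer of a point $z_0\in\R^4$, and $q(z_0)=0$ because $U$ fixes $z_0$. The group $H$ is transitive on $\R^4\setminus\{z_0\}$. So in both cases $\iota$ is a multiple of Lebesgue measure, apart from a possible atom in $\{q=0\}$. Counting points in large balls and using dominated convergence shows that the multiple is $1$.
\end{proof}

\section{Sublevel sets in analytic families}

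The estimate \eqref{e:good} below is the $(C,\alpha)$-good property of \cite{KM}. We need it uniformly in parameters. This is a standard consequence of Noetherianity, and we include the argument.

\begin{lem}\label{l:good}
Let $f(\tau,p)$ be real analytic near $J\times P$, where $J$ is a compact interval and $P\subset\R^n$ is compact. There are $C>0$ and $0<\beta\le1$ such that for all $p\in P$, all intervals $J'\subset J$ and all $\zeta>0$, the function $f=f(\cdot,p)$ satisfies
\begin{gather}
\sup_J|\partial_\tau f|\le C\sup_J|f|,\label{e:bernstein}\\
\big|\{\tau\in J':|f(\tau)|<\zeta\sup\nolimits_{J'}|f|\}\big|\le C\zeta^\beta|J'|.\label{e:good}
\end{gather}
Property \eqref{e:good} passes to scalar multiples and to maxima of absolute values.
\end{lem}

\begin{proof}
Near $(\tau_0,p_0)$ write $f=\sum_jc_j(p)(\tau-\tau_0)^j$. The ring of analytic germs is Noetherian, so the ideal generated by the $c_j$ is generated by $c_0,\dots,c_N$ for some $N$. By Krull's intersection theorem,
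\[
f=\sum_{j\le N}c_j(p)\big((\tau-\tau_0)^j+(\tau-\tau_0)^{N+1}h_j(\tau,p)\big)
\]
with $h_j$ analytic. The Wronskian of the functions in parentheses is nonzero at $\tau_0$. So for each $N'\ge N$, the function $m_{N'}=\max_{j\le N'}|\partial_\tau^jf|$ is comparable to $\max_{j\le N}|c_j(p)|$ near $(\tau_0,p_0)$. Since $J\times P$ is compact and $J$ is connected, there is one $N\ge1$ with $\sup_Jm_{N+1}\ll\inf_Jm_N$ for all $p$.

If $f\not\equiv0$, normalize it so that both sides are $\asymp1$. Rescale an interval of length $l$ to $[0,1]$. There $f$ is within $O(l^{N+1})$, in the $C^N$ norm, of a polynomial of degree at most $N$ and norm $\gg l^N$. By compactness, every such polynomial has a derivative of some order $0\le j\le N$ which is comparable to its norm throughout $[0,1]$. For small $l$ the same is then true of $f$, and van der Corput's sublevel estimate gives \eqref{e:good} with $\beta=1/N$.

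The argument also shows that $\sup|f|\gg1$ on every interval of a fixed small length. This gives \eqref{e:bernstein}, and it gives \eqref{e:good} for longer intervals by subdivision. The last assertion is immediate.
\end{proof}

\end{document}
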